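\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}[theorem]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\title{\textbf{Near-Ramanujan graphs of every degree\\ from a single lifting rule}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lifting rule is a finite table that turns a labeled graph into a labeled covering of it. Rules whose iterates are Ramanujan graphs come from automorphic forms and are known only in degrees $d$ for which $d-1$ is a prime power. Bondarenko, Grigorchuk and Vdovina asked whether such a rule exists in every degree. We answer this question up to an arbitrarily small error: for every $d\geq 3$ and $\eps>0$, one rule, given by a reversible Mealy automaton, generates an infinite tower of $d$-regular graphs whose nontrivial eigenvalues are at most $2\sqrt{d-1}+\eps$ in absolute value. The graphs are of Margulis type. They are defined by a fixed finite list of affine maps over $\bF_2[t]$, or over $\mathbb{Z}$, reduced modulo the powers of any large prime. As a consequence, every degree admits near-Ramanujan graphs in which each bit of a neighbor depends on a bounded number of bits of the vertex. The proof uses no automorphic forms.

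\vspace{0.1cm}\textit{2020 Mathematics Subject Classification}: 05C48, 05C50, 20E08, 68Q45

\textit{Keywords}: Ramanujan graph, iterated lift, Mealy automaton, property (T), local expander.
\end{abstract}

\section{Introduction}

For a finite $d$-regular graph $Y$, let $\lambda(Y)$ be the norm of its adjacency operator on the orthogonal complement of the constants. By the Alon--Boppana theorem, $\lambda(Y)\geq 2\sqrt{d-1}-o(1)$ as the size of $Y$ grows. The arithmetic Ramanujan graphs of \cite{LPS,Margulis88,Morgenstern} reach this bound when $d-1$ is a prime power. In the remaining degrees, Ramanujan graphs were obtained by interlacing families in the bipartite case \cite{MSS} and by random matrix theory in the non-bipartite case \cite{HMY}. A deterministic polynomial-time construction of the latter was recently announced in \cite{OpenAI}.

These methods select a new graph for each size. It is much more restrictive to require that a whole infinite family be generated by one finite table. Bondarenko, Grigorchuk and Vdovina \cite{BGV} achieved this in degree $q+1$ for odd prime powers $q$. They associate with a reversible Mealy automaton $M$ a lifting rule $L_M$, which replaces each labeled edge by a labeled matching that depends only on the label (see Section~\ref{sect:automata}), and they find automata for which the iteration gives Ramanujan graphs. Kharlampovich and Vdovina \cite{KV} then proved that the Bellaterra automaton generates cubic Ramanujan graphs; related arithmetic towers appear in \cite{KPV}. All these results rest on the Ramanujan--Petersson bounds, so $d-1$ has to be the order of a finite field. Automata that generate expanders can also be built from property~(T) \cite{GM} or from the zig-zag product \cite{Bondarenko}, but the resulting estimates do not approach the Alon--Boppana bound.

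Problem~2 in \cite{BGV} asks whether every degree admits a lifting rule that generates Ramanujan graphs. We show that the answer is positive if an arbitrarily small error is allowed.

\begin{theorem}\label{thm:rule}
For every $d\geq 3$ and $\eps>0$, there exist a reversible Mealy automaton $M$ and a finite $d$-regular graph $Y$, with edges oriented and labeled by states of $M$, such that the iterated lifts $L_M^n(Y)$ form an infinite tower of $d$-regular graphs and
\[
\lambda(L_M^n(Y))\leq 2\sqrt{d-1}+\eps \quad \mbox{for all $n\geq 0$.}
\]
\end{theorem}

The graphs have an algebraic description in the spirit of the first expanders of Margulis \cite{Margulis73}. Let $\cO$ be one of the rings $\mathbb{Z}$ and $\bF_2[t]$. Suppose that every edge $f$ of a graph $Y$ is oriented and carries an invertible affine map $\phi_f$ of $\cO^D$. For a prime $p$ of $\cO$, let $Y_{p,n}$ be the graph with the vertex set $V(Y)\times(\cO/p^n)^D$ in which $(y,v)$ is joined to $(y',\phi_f(v))$ for every edge $f$ from $y$ to $y'$.

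\begin{theorem}\label{thm:affine}
For every $d\geq 3$ and $\eps>0$, there exist a finite $d$-regular graph $Y$, whose order is a power of two, a dimension $D\geq 1$, and invertible affine maps $\phi_f$ of $\cO^D$, $f\in E(Y)$, such that
\[
\lambda(Y_{p,n})\leq 2\sqrt{d-1}+\eps
\]
for all but finitely many primes $p$ and all $n\geq 0$.
\end{theorem}

\begin{corollary}\label{cor:local}
For every $d\geq 3$ and $\eps>0$, there exist $a,b\geq 1$ and $d$-regular graphs on the sets $\{0,1\}^{a+bn}$, $n\geq 0$, with $\lambda\leq 2\sqrt{d-1}+\eps$, such that the neighbors of a vertex are computed by finite-state transducers independent of $n$. Every bit of a neighbor depends on at most $a+2b$ bits of the vertex.
\end{corollary}

Ramanujan graphs of bounded locality were constructed for $d=3$ in \cite{VW} and for $d-1$ a prime power in \cite{BSS}. For an arbitrary fixed degree, Mohanty, O'Donnell and Paredes \cite{MOP} reach the bound $2\sqrt{d-1}+\eps$ in time polynomial in the number of vertices, and their version with fast access to neighbors uses a random seed whose length grows with the graph. The deterministic constructions with fast access in \cite{BT} and \cite{Alon} give $d^{1/2+o(1)}$ and $(2+o(1))\sqrt{d}$, respectively, where $o(1)$ refers to $d\to\infty$.

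We do not solve the problem of \cite{BGV} in its exact form. Our rule depends on $\eps$. Our automaton has many more than $d$ states, so the graphs are not its full action graphs. Finally, one parameter of the construction is fixed by a compactness argument, and we give no bound on the size of the rule. The following question remains open already for $d=7$.

\begin{problem}
Suppose that $d-1$ is not a prime power. Is there a lifting rule for which the eigenvalues that first appear at level $n$ are at most $2\sqrt{d-1}+o(1)$ in absolute value as $n\to\infty$?
\end{problem}

Let us describe the proof. We fix a graph of large girth and switch on its edges one at a time, with trees attached in place of the missing ones. Each step raises the norm of the adjacency operator by at most $\eps$, and the task is to keep these errors from adding up. A fixed rule contains only finitely many random choices, so we take the randomness from the graph itself, namely from the frequencies in the Fourier expansion along the fiber. Each edge gets its own set of coordinates, much larger than the sets of all earlier edges. For most values of the frequency in these coordinates, the graph built so far has no large eigenvalue. The new edge carries the exceptional frequencies away, and this prevents its error from being added to the earlier ones.

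Several ingredients have earlier sources. The treatment of an abelian lift as a family of signings, estimated on average, follows \cite{BL,ACKM,JMOPT}. The splitting of a vector into a flat and a thin part is a nonlinear relative of the analysis of the zig-zag product \cite{RVW}. We also use the IMS localization formula \cite{CFKS} and the device of conditioning on a few random coordinates to reduce entropy, as in \cite{RT}.

\vspace{0.2cm}
The paper has the following plan. Section~\ref{sect:prelim} lists the results that we quote. Section~\ref{sect:criterion} gives a criterion under which the errors do not accumulate. Section~\ref{sect:small} contains two combinatorial lemmas on small subgraphs of coverings. We define the affine maps in Section~\ref{sect:construction} and prove Theorem~\ref{thm:affine} in Section~\ref{sect:spectrum}. The last section derives Theorem~\ref{thm:rule} and Corollary~\ref{cor:local}.

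\section{Coverings and representations}\label{sect:prelim}

In this section, we fix notation and state the known results used later. Throughout, $d\geq 3$, $q=d-1$ and $\rho=2\sqrt{q}$. We fix $\eps>0$ with $\rho+4\eps<d$ and prove Theorem~\ref{thm:affine} with $4\eps$ in place of $\eps$.

\vspace{0.2cm}
\textbf{Graphs.}
We write $\|H\|$ for the spectral radius of a finite graph $H$. An \textit{immersion} is a morphism of graphs that is injective on the edges at each vertex. An edge is said to \textit{lie over} its image. We need two facts.

\begin{itemize}
\item[(R)] Let $Y$ be a finite $d$-regular graph with $\lambda(Y)\leq\rho+\eps$, and let $Y'$ be a uniformly random $n$-lift of $Y$. As $n\to\infty$, we have $\lambda(Y')\leq\rho+\eps$ with probability tending to one \cite{Bordenave,BC}. For fixed $L$, the girth of $Y'$ exceeds $L$ with probability bounded away from zero, because the numbers of short cycles are asymptotically independent and Poisson \cite[Section~5]{GJR}.
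\item[(M)] A nonempty finite graph of girth at least $g$ with $|E|\geq(1+\alpha)|V|$, where $\alpha>0$, has at least $(1+2\alpha)^{g/2-1}$ vertices \cite{AHL}.
\end{itemize}

\textbf{The base graph.}
Choose an integer $r_0\geq 1$ with $2d/r_0^2\leq\eps$. By Friedman's theorem \cite{Friedman} and (R), there is a $d$-regular graph $G$ of girth greater than $2r_0$ with $\lambda(G)\leq\rho+\eps$, whose order is a power of two. Let $e_1,\ldots,e_m$ be its edges, with $e_j$ oriented from $y_j$ to $y'_j$. Let $F$ be the free group on $g_1,\ldots,g_m$, and put $F_j=\langle g_1,\ldots,g_j\rangle$ and $F_0=\{1\}$.

An $F$-set $\Omega$ defines a covering $G[\Omega]$ of $G$ with the vertex set $V(G)\times\Omega$. For every $\omega\in\Omega$ it has an edge $(j,\omega)$ of \textit{type} $j$, which goes from $(y_j,\omega)$ to $(y'_j,g_j\omega)$. Every $n$-lift of $G[\Omega]$ has the form $G[\Omega']$ for an equivariant map $\Omega'\to\Omega$. Put
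\[
A=\sum_{j=1}^m \bigl(\mathsf{e}_{y'_jy_j}\otimes g_j+\mathsf{e}_{y_jy'_j}\otimes g_j^{-1}\bigr),
\]
where $\mathsf{e}_{yy'}$ are matrix units. For a unitary representation $\pi$ of $F$ on $\cH$, we get a self-adjoint operator $\pi(A)$ on $\mathbb{C}^{V(G)}\otimes\cH$. When $\cH=\ell^2(\Omega)$, this is the adjacency operator of $G[\Omega]$. Note that a forest of degree at most $d$ with unitary weights on the edges has norm at most $\rho$, since the weights can be removed by conjugation.

\vspace{0.2cm}
\textbf{Arithmetic groups.}
For $s\geq 3$, the group $\cO^s\rtimes\SL_s(\cO)$ has property (T), being a lattice in the corresponding group over $\mathbb{R}$ or $\bF_2((t^{-1}))$; see \cite[Corollary~1.4.16, Theorem~1.7.1]{BHV}. The group
\[
\Gamma(s,b)=\left\{\begin{pmatrix} g&0\\ u&1_b\end{pmatrix} : g\in\SL_s(\cO),\ u\in\cO^{b\times s}\right\}
\]
is a product of $b$ subgroups of this form. Hence its isometric actions on Hilbert spaces have bounded orbits, and it has property (T) as well. Taking a convolution power of a lazy generating measure, we obtain the following statement.

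\begin{itemize}
\item[(T)] For every $\delta>0$ there is a symmetric, finitely supported probability measure $\mu$ on $\Gamma(s,b)$ such that, in every unitary representation, the operator of averaging over $\mu$ is within $\delta$ of the projection onto the invariant vectors.
\end{itemize}

We also fix a homomorphism $\theta:F\to\SL_2(\cO)$ with $\tr\theta(w)\neq 2$ for all $w\neq 1$, for example an isomorphism onto a Schottky subgroup. Let $R=\cO/p^n$. A vector or a matrix over $R$ is \textit{primitive} if it is nonzero modulo $p$. Let $P$ be the set of primitive rows in $R^2$, with the action $w\cdot a=a\theta(w)^{-1}$. If $w\neq 1$ fixes a point of $P$, then $p^n$ divides the nonzero element $\det(\theta(w)-1)=2-\tr\theta(w)$, whose norm is at most exponential in the length $|w|$. Therefore
\begin{equation}\label{eqn:girth}
\mathrm{girth}(G[P])\geq c_0\log|R|,
\end{equation}
where $c_0>0$ depends only on $\theta$.

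\section{Adding one edge at a time}\label{sect:criterion}

In this section, we bound $\|\pi(A)\|$ by passing along the chain $F_0<F_1<\ldots<F_m$. For a unitary representation $\pi$ of a group containing $F_j$, put
\[
\nu_j(\pi)=\bigl\|\bigl(\Ind_{F_j}^F\pi|_{F_j}\bigr)(A)\bigr\|.
\]
We also write $\nu_j(\cK)$ for an $F_j$-invariant subspace $\cK$. Geometrically, the edges of types greater than $j$ are replaced by infinite trees. We have $\nu_0(\pi)\leq\rho$ and $\nu_m(\pi)=\|\pi(A)\|$. The value of $\nu_j$ on a direct sum is the supremum of its values on the summands.

\begin{lemma}\label{lem:one}
Every unitary representation $\pi$ of $F_j$ satisfies $\nu_j(\pi)\leq\max(\nu_{j-1}(\pi),\rho)+\eps$.
\end{lemma}
\begin{proof}
All operators are taken in the representation $\tau=\Ind_{F_j}^F\pi$. For $y\in V(G)$, put $\vartheta(y)=\frac{\pi}{2}\min(1,\mathrm{dist}(y,e_j)/r_0)$, and consider the diagonal matrices $c=\cos\vartheta$ and $s=\sin\vartheta$. In the operator $A-cAc-sAs$, an edge $yy'$ has weight $1-\cos(\vartheta(y)-\vartheta(y'))\leq 2/r_0^2$. Hence this operator has norm at most $\eps$. The support of $c$ spans a tree, so $|\langle Ac\xi,c\xi\rangle|\leq\rho\|c\xi\|^2$.

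Let $\Pi$ be the projection onto the vertices other than the ends of $e_j$. Then $s=\Pi s$, and $\Pi A\Pi$ involves only the subgroup $F'=\langle g_i : i\neq j\rangle$. This subgroup acts freely on $F/F_j$ outside the orbit of the trivial coset, whose stabilizer is $F_{j-1}$. So $\tau|_{F'}$ is the sum of $\Ind_{F_{j-1}}^{F'}\pi$ and a multiple of the regular representation. The first summand is contained in the restriction of $\Ind_{F_{j-1}}^F\pi$ to $F'$. It follows that $|\langle As\xi,s\xi\rangle|\leq\max(\nu_{j-1}(\pi),\rho)\|s\xi\|^2$. It remains to use $c^2+s^2=1$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $\pi$ be a unitary representation of $F$. Suppose that for every $j=1,\ldots,m$ there is a closed $F_{j-1}$-invariant subspace $\cK_j$ such that
\begin{enumerate}
\item[(a)] $\nu_{j-1}(\cK_j^{\perp})\leq\rho+2\eps$;
\item[(b)] $\pi(w)\cK_j\perp\cK_j$ for all $w\in F_j\setminus F_{j-1}$.
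\end{enumerate}
Then $\|\pi(A)\|\leq\rho+3\eps$.
\end{proposition}
\begin{proof}
Let $\cK$ be the closed span of the $F_j$-translates of $\cK_j$. By (b), we have $\cK\cong\Ind_{F_{j-1}}^{F_j}\cK_j$. Induction in stages gives $\nu_j(\cK)=\nu_{j-1}(\cK_j)\leq\nu_{j-1}(\pi)$. The complement $\cK^\perp$ is contained in $\cK_j^\perp$, so $\nu_j(\cK^\perp)\leq\rho+3\eps$ by (a) and Lemma~\ref{lem:one}. Thus $\nu_j(\pi)\leq\max(\nu_{j-1}(\pi),\rho+3\eps)$ for all $j$.
\end{proof}

\section{Small subgraphs of coverings}\label{sect:small}

In this section, we prove two lemmas that will allow us to count closed walks much longer than the girth. The first says that a graph with spectral radius above $\rho$ has many cycles over a very small set of edges of the base.

\begin{lemma}\label{lem:hubs}
For every $\delta>0$ there exist $\eta>0$ and $L$ with the following property. Let $Y$ be a finite $d$-regular graph of girth greater than $L$, and let $H$ be a finite graph immersed in $Y$ with $\|H\|>\rho+\eps$. Then there are a set $J\subset E(Y)$ with $|J|\leq\delta|E(Y)|$ and a subgraph $H'\subset H$ such that all edges of $H'$ lie over $J$ and $|E(H')|>(1+\eta)|V(H')|$.
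\end{lemma}
\begin{proof}
Choose an integer $s$ so large that
\[
K=\frac{(1+\eps/\rho)^{2s}}{d^2(2s+1)^2}
\]
satisfies $K\geq 120$ and $200s/K^2\leq\delta/8$. Put $\eta=1/(4s+2)$, and choose $L\geq 4s$ with $4sdq^{2s}\leq\delta L/8$.

\textit{A set with many paths.} We may assume that $H$ is connected. Let $A_H$ be its adjacency matrix and $\varphi>0$ its Perron eigenvector. Put $U_i=\{d^i\leq\varphi<d^{i+1}\}$ and $\varphi_i=\varphi 1_{U_i}$. The indices $i$ of adjacent vertices differ by at most one. Hence at most $2s+1$ terms of the sum $\|H\|^s\varphi=\sum_iA_H^s\varphi_i$ are nonzero at any vertex, and $\|A_H^s\varphi_i\|^2\geq\|H\|^{2s}\|\varphi_i\|^2/(2s+1)$ for some nonempty $U=U_i$. Therefore
\[
\langle A_H^{2s}1_U,1_U\rangle\geq(2s+1)K\rho^{2s}|U|.
\]
In the $d$-regular tree, two vertices at distance $r$ are joined by at most $\rho^{2s}q^{-r/2}$ walks of length $2s$, because the tree has norm $\rho$ and its spheres of radius $r$ have at least $q^r$ points. We group the walks in $H$ by their non-backtracking reductions. For some even $r\leq 2s$, this gives at least $Kq^{r/2}|U|$ non-backtracking walks of length $r$ with both ends in $U$. Since $K>1$, we have $r\geq 2$. Let $\mathcal{P}$ be the set of the corresponding unoriented paths, so $|\mathcal{P}|\geq\frac12Kq^{r/2}|U|$.

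\textit{Random selection.} Mark the vertices of $Y$ independently with probability $\sigma=10/(Kq^{r/2})$, and mark a vertex of $H$ if its image is marked. Let $J$ be the set of edges of all paths of length $r$ in $Y$ with both ends marked. We \textit{select} a path from $\mathcal{P}$ if
\begin{enumerate}
\item[(i)] both of its ends are marked;
\item[(ii)] the ball of radius $r/2$ around the image of its midpoint has no other marked vertex;
\item[(iii)] $|J|\leq\delta|E(Y)|$.
\end{enumerate}
Condition (i) has probability $\sigma^2$. Given (i), condition (ii) fails with probability at most $3q^{r/2}\sigma\leq 1/4$. The conditional expectation of $|J|$ is at most
\[
r\bigl(\sigma^2q^r|E(Y)|+2dq^r\bigr)\leq\delta|E(Y)|/4,
\]
where we used $|E(Y)|>L$. So (iii) also fails with conditional probability at most $1/4$. The expected number of selected paths is thus at least $\sigma^2|\mathcal{P}|/2\geq\frac52\sigma|U|$. We fix an outcome in which the number $a$ of selected paths is more than twice the number of marked vertices in $U$. In particular $a>0$, and (iii) holds.

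Let $H'$ be the union of the selected paths. The midpoint $v$ of a selected path lies on no other selected path. Indeed, a path of length at most $r/2$ from $v$ to a marked vertex is one of the two halves of the given path, by (ii), the girth assumption and the immersion property. So any selected path through $v$ has $v$ as its midpoint and has the same two halves.

Removing the midpoints from $H'$ removes $a$ vertices and $2a$ edges. Every component of the remainder contains a marked vertex of $U$. Hence $|E(H')|-|V(H')|>a-a/2$, while $|V(H')|\leq(2s+1)a$.
\end{proof}

The second lemma excludes such subgraphs when each edge of the base changes its own coordinate.

\begin{lemma}\label{lem:entropy}
For all $\eta,C>0$ there exists $L$ such that, for every finite $d$-regular graph $Y$ of girth greater than $L$, the following holds when $g$ is sufficiently large. Let $H$ be a graph with at most $e^{Cg}$ vertices, immersed both in $Y$ and in a graph $Y'$ of girth at least $g$. Suppose that there are functions $z_c$ on $V(H)$, $c\in E(Y)$, such that
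\begin{enumerate}
\item[(i)] $z_c$ takes equal values at the ends of every edge that does not lie over $c$;
\item[(ii)] the image in $Y'$ of an edge over $c$ is determined by $c$ and the values of $z_c$ at its two ends, ordered by a fixed orientation of $c$.
\end{enumerate}
Then $|E(H)|\leq(1+\eta)|V(H)|$.
\end{lemma}
\begin{proof}
Put $\alpha=\eta/(4d)$, $\beta=\frac17\log(1+2\alpha)$, $K=2C/(\alpha^2\beta)$ and $L=\lceil dK/\alpha\rceil$. Let $n=|V(H)|$ and $b=|E(Y)|$. We call the image of an edge in $Y$ its \textit{color}. We regard the $z_c$ as random variables on $V(H)$ with the uniform measure, and write $\Ent$ for Shannon entropy.

Let $c_1,c_2,\ldots$ be independent uniform colors. Let $W=\{c_1,\ldots,c_i\}$, where $i$ is uniform in $\{0,\ldots,\lceil\alpha b\rceil-1\}$, and put $z_W=(z_c)_{c\in W}$. By the chain rule, the expectation of $\sum_c\Ent(z_c\mid z_W)$ is at most $(\log n)/\alpha$. The expected number of edges with color in $W$ is at most $\alpha dn/2$. We can therefore fix $W$ so that
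\[
\sum_c\Ent(z_c\mid z_W)\leq 2Cg/\alpha
\]
and at most $\alpha dn$ edges have color in $W$. A color $c$ is \textit{rare} at a vertex $v$ if the value $z_c(v)$ has conditional probability less than $e^{-\beta g}$ given $z_W=z_W(v)$. On average, a vertex has at most $2C/(\alpha\beta)=\alpha K$ rare colors. So at most $\alpha n$ vertices have more than $K$ of them.

Delete the edges at these vertices and the edges with color in $W$; there are at most $2\alpha dn$ in total. Then repeatedly remove vertices of degree at most one. We obtain a graph $H_1$ with $n_1$ vertices, having lost at most $n-n_1$ further edges. By (i), $z_W$ is constant on every component of $H_1$.

Call an edge \textit{special} if its color is rare at one of its ends. A non-backtracking walk of length $L$ in $H_1$ has distinct colors. By (i), the color of any special edge of the walk is rare at its first or its last vertex. So the walk has at most $2K$ special edges. The uniform measure on directed edges is stationary for the non-backtracking random walk on $H_1$. Hence the proportion of special edges is at most $2K/L$, and their number is at most $\alpha n$. We delete them too.

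Let $H_2$ be a component of what remains. Each $z_c$ takes at most $e^{\beta g}$ values at the vertices of $H_2$ where $c$ is not rare. By (ii), the image of $H_2$ in $Y'$ has at most $be^{2\beta g}$ edges, which is less than $(1+2\alpha)^{g/2-1}$ for large $g$. By (M), all subgraphs of the image satisfy $|E|\leq(1+\alpha)|V|$. Let $n(y)$ be the number of vertices of $H_2$ over a vertex $y$. At most $\min(n(y),n(y'))$ edges lie over an edge $yy'$. Summing the inequality over the subgraphs of the image spanned by the sets $\{y : n(y)\geq i\}$, $i\geq 1$, we get $|E(H_2)|\leq(1+\alpha)|V(H_2)|$. Altogether,
\[
|E(H)|\leq 2\alpha dn+(n-n_1)+\alpha n+(1+\alpha)n_1\leq(1+\eta)n.\qedhere
\]
\end{proof}

\section{Construction of the affine maps}\label{sect:construction}

In this section, we define the graph $Y$ and the maps $\phi_f$. They depend on an integer $N\geq 3$, but not on $p$ or $n$. We shall choose finite $F$-sets with equivariant maps
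\[
X\to X_m\to\ldots\to X_1\to X_0.
\]
Each of them is obtained from (R) by a lift whose degree is a power of two. In particular, the corresponding coverings of $G$ satisfy $\lambda\leq\rho+\eps$.

\vspace{0.2cm}
\textbf{Small sets of edges.}
Let $\eta$ and $L$ be given by Lemma~\ref{lem:hubs} for $\delta=1/(mN)$. Choose $X_0$ so that $G[X_0]$ has girth greater than $L$. Let $\cJ$ be the family of all sets of at most $|X_0|/N$ edges of $G[X_0]$.

\vspace{0.2cm}
\textbf{Coordinates.}
We define disjoint finite sets $I_1,\ldots,I_m$ and the $F$-sets $X_1,\ldots,X_m$ by induction. We write $I$, $I_{<j}$ and $I_{\geq j}$ for the corresponding unions. At step $j$, put $b_j=|I_{<j}|+N$ and choose $\beta_j$ with
\begin{equation}\label{eqn:beta}
2\beta_j\log\frac{\rho+2\eps}{\rho+\eps}\geq 2Nb_j+2|I_{<j}|+5.
\end{equation}
Choose $X_j$ so that the girth of $G[X_j]$ exceeds the bound of Lemma~\ref{lem:entropy} for $\eta$ and $C=2\beta_j(\log d)/c_0$. The set $I_j$ is the disjoint union of the set
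\[
S_j=\cJ\times E(G[X_j])\times\{1,2\}
\]
and of $N^2$ \textit{blocks} $B_j(r,i)$, $1\leq r,i\leq N$, each of size $b_j$. The $N$ blocks with a given $r$ form the $r$-th \textit{band}.

\vspace{0.2cm}
\textbf{Labels.}
Let $\mu_j$ be the measure on $\Gamma_j=\Gamma((N-1)b_j,|S_j|)$ given by (T) for $\delta=1/N$. A \textit{random label of type $j$} is a tuple $(r,i,Q,\gamma)$ with independent entries. Here $r$ and $i$ are uniform in $\{1,\ldots,N\}$, the matrix $Q$ is uniform in $\{0,1\}^{N\times I_{\geq j}}$, and $\gamma$ has law $\mu_j$.

When a word $w$ is applied to a point $x$ of an $F$-set, a letter $g_j$ acting at $x'$ \textit{uses} the edge $(j,x')$, and a letter $g_j^{-1}$ acting at $x'$ uses the edge $(j,g_j^{-1}x')$. We choose $X$, and a label of type $j$ on every edge of type $j$ in $Y=G[X]$, so that the following holds.

\begin{itemize}
\item[(E)] Let $w$ be a reduced word of length at most $N$ whose rightmost letter is $g_j^{\pm1}$. For uniform $x\in X$, let $f_1,\ldots,f_s$ be the edges of type $j$ used by $w$, in order of use. Then the joint law of the image of $f_1$ in $G[X_0]$ and the labels of $f_1,\ldots,f_s$ is at most twice the law of a uniform edge of type $j$ and $s$ random labels, all independent.
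\end{itemize}

To achieve this, take a random lift of $G[X_m]$ of large degree and independent random labels. With high probability, the edges $f_1,\ldots,f_s$ are distinct for all but $o(|X|)$ points $x$. Each edge is used for at most $N$ points $x$. By Chebyshev's inequality, each of the finitely many frequencies in (E) converges in probability to its value under the product law.

\vspace{0.2cm}
\textbf{The maps.}
Let $f$ be an edge of $Y$ of type $j$ with label $(r,i,Q,\gamma)$. Its \textit{target} is the block $B=B_j(r,i)$. Let $B'$ be the union of the other blocks of the same band. A coordinate $(J,c,1)$ or $(J,c,2)$ in any of the sets $S_1,\ldots,S_m$ is \textit{hidden from $f$} if $f$ lies over an edge of $J$. We define $\Lambda_f\in\SL_{I}(\cO)$ as the following two operations on a column $k\in\cO^I$, performed in this order.
\begin{enumerate}
\item Let $k^*$ be the restriction of $k$ to $I_{\geq j}$, with zeros substituted for the coordinates in $B$ and for those hidden from $f$. Add the vector $(k_{I_{<j}},Qk^*)\in\cO^{b_j}$ to $k_B$.
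\item Apply $\gamma$ to $(k_{B'},k_{S_j})$.
\end{enumerate}
Thus $\Lambda_f$ changes only coordinates in $I_j$. It fixes the basis vector of every coordinate in $S_{j+1},\ldots,S_m$ that is hidden from $f$.

For a matrix $u$ with two rows and with columns indexed by $I$, let $u^{J,c}$ be the $2\times2$ matrix formed by the columns $(J,c,1)$ and $(J,c,2)$. Define $T_f\in\cO^{2\times I}$ as follows: $T_f^{J,c}$ is the identity matrix whenever $f$ lies over $c$, and all other entries are zero. Finally, put
\[
\phi_f(v)=\theta(g_j)\,v\,\Lambda_f^{-1}+T_f,\qquad v\in\cO^{2\times I}.
\]

\section{The spectrum of the lifts}\label{sect:spectrum}

In this section, we prove that the maps $\phi_f$ satisfy Theorem~\ref{thm:affine} for a suitable $N$. Let $R=\cO/p^n$ with $n\geq1$. We always assume that $|\cO/p|$ is sufficiently large in terms of the data of Section~\ref{sect:construction}.

\vspace{0.2cm}
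\textbf{Frequencies.}
We have $Y_{p,n}=G[X\times R^{2\times I}]$. It is convenient to use the larger $F$-set $\Omega=X\times\SL_2(R)\times R^{2\times I}$ with the action
\begin{equation}\label{eqn:action}
g_j(x,h,u)=\bigl(g_jx,\ h',\ u\Lambda_f^{-1}+h'^{-1}T_f\bigr),\qquad h'=\theta(g_j)h,\quad f=(j,x).
\end{equation}
The map $(x,h,u)\mapsto(x,hu)$ is equivariant.

Fix an additive character $\psi$ of $R$ that is nontrivial on $p^{n-1}R$. The characters of $R^{2\times I}$ are $\chi_k(u)=\psi(\tr(uk))$, where the \textit{frequency} $k$ runs over $R^{I\times2}$. A function $\xi$ on $\Omega$ has Fourier coefficients $\xi(x,k)\in\ell^2(\SL_2(R))$, normalized so that $\|\xi\|^2=\sum\|\xi(x,k)\|^2$. By (\ref{eqn:action}), the generator $g_j$ maps the $(x,k)$-component isometrically onto the $(g_jx,\Lambda_fk)$-component. In particular, the functions with primitive frequencies form an invariant subspace $\cH$. Let $\pi$ be the representation of $F$ on $\cH$.

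Now fix $j$. The \textit{tail} of a frequency $k$ is the matrix $\kappa=k_{I_{\geq j}}$. The space $\cL_\kappa\subset\ell^2(\Omega)$ of functions all of whose frequencies have tail $\kappa$ is $F_{j-1}$-invariant.

\begin{definition}
A tail $\kappa$ is \textit{good} if $\nu_{j-1}(\cL_\kappa)\leq\rho+2\eps$, and \textit{bad} otherwise.
\end{definition}

For $a\in P$, let $U_a$ be the group of matrices whose rows in $S_j$ are multiples of $a$ and whose other rows are zero.

\begin{lemma}\label{lem:good}
For every $a\in P$, the proportion of bad tails in any coset of $U_a$ is at most $|R|^{-2Nb_j-1}$.
\end{lemma}
\begin{proof}
The frequencies whose tails lie in the given coset form a coset $k_0+U$, where $U=R^{I_{<j}\times2}\oplus U_a$. Let $\cL$ be the sum of the corresponding spaces $\cL_\kappa$. For edges $f$ of type less than $j$, the matrix $\Lambda_f$ preserves $U$. So $F_{j-1}$ acts on
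\[
Z=X\times\SL_2(R)\times(R^{2\times I}/U^\perp),
\]
where $U^\perp$ is the annihilator of $U$. The restrictions of $\chi_{k_0}$ to the fibers of $\Omega\to Z$ form an orthogonal basis of $\cL$, which $F_{j-1}$ permutes up to scalars of modulus one. Hence $\Ind_{F_{j-1}}^F\cL$ has a basis with the same property indexed by $\widehat Z=F\times_{F_{j-1}}Z$. In this basis, a diagonal entry of $A^{2\ell}$ is at most the number of closed walks of length $2\ell$ at the corresponding vertex of $G[\widehat Z]$. Put $\ell=\lceil\beta_j\log|R|\rceil$.

\textit{We claim that every ball of radius $\ell$ in $G[\widehat Z]$ has spectral radius at most $\rho+\eps$.} Suppose not. The map $Z\to X$ extends equivariantly to $\widehat Z$, so the ball is immersed in $G[X_0]$. Lemma~\ref{lem:hubs} gives $J\in\cJ$ and a subgraph $H$ of the ball that lies over $J$ and satisfies $|E(H)|>(1+\eta)|V(H)|$. Removing vertices of degree at most one preserves this inequality, so we may assume that there are none. The Schreier graph of $\widehat Z$ is the Schreier graph of the $F_{j-1}$-set $Z$ with trees attached, and a non-backtracking walk that moves outward in one of these trees never returns. Since $H$ is finite and immersed in this Schreier graph, all its vertices belong to $V(G)\times Z$, and all its edges have types less than $j$.

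For $c\in E(G[X_j])$, put $z_c(x,h,u)=a\,u^{J,c}\in R^2$. This is well defined on $Z$, because $U\supset U_a$. Consider an edge of $H$ over an edge $f$ of $Y$. The coordinates $(J,c,1)$ and $(J,c,2)$ are hidden from $f$, so $(u\Lambda_f^{-1})^{J,c}=u^{J,c}$. By (\ref{eqn:action}), the function $z_c$ increases along this edge by $ah'^{-1}$ if $f$ lies over $c$, and does not change otherwise. The equivariant map $(x,h,u)\mapsto ah^{-1}$ immerses $H$ in $G[P]$, and the image of an edge over $c$ is determined by $c$ and $ah'^{-1}$. Finally, $|V(H)|\leq d^{\ell+1}\leq|R|^{2\beta_j\log d}$. In view of (\ref{eqn:girth}), Lemma~\ref{lem:entropy} applies to the graphs $G[X_j]$ and $G[P]$ with $g=c_0\log|R|$. It gives $|E(H)|\leq(1+\eta)|V(H)|$, a contradiction.

Let $\Pi$ be the projection onto the subspace $\mathbb{C}^{V(G)}\otimes\cL$ that corresponds to the trivial coset in the induced representation. By the claim,
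\[
\tr(\Pi A^{2\ell}\Pi)\leq|V(G)||Z|(\rho+\eps)^{2\ell}\leq|V(Y)|\,|R|^{3+2|I_{<j}|}\,|U_a|\,(\rho+\eps)^{2\ell}.
\]
On the other hand, the operator $(1-\Pi)A(1-\Pi)$ is supported on a forest, so it has norm at most $\rho$. It differs from $A$ by an operator of finite rank. Hence, for every bad $\kappa$, the operator $A$ has a unit eigenvector $\zeta$ in the part induced from $\cL_\kappa$, with an eigenvalue of modulus greater than $\rho+2\eps$. From $|\langle A\zeta,\zeta\rangle|\leq\rho+2d\|\Pi\zeta\|$ we get $\|\Pi\zeta\|\geq\eps/d$. Thus every bad tail contributes at least $(\eps/d)^2(\rho+2\eps)^{2\ell}$ to the trace. We may assume that $|R|\geq(d/\eps)^2|V(Y)|$, and then the lemma follows from (\ref{eqn:beta}).
\end{proof}

\textbf{Leaving the bad tails.}
For $\xi\in\cH$, let $\xi[x,\kappa]^2$ be the sum of $\|\xi(x,k)\|^2$ over the frequencies $k$ with tail $\kappa$.

\begin{definition}
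A vector $\xi\in\cH$ is \textit{$C$-flat} if there is a function $\varphi\geq0$, supported on the bad tails, such that $\sum_\kappa\varphi(\kappa)^2\leq1$ and $\xi[x,\kappa]^2\leq C\varphi(\kappa)^2/|X|$ for all $x$ and $\kappa$.
\end{definition}

\begin{lemma}\label{lem:escape}
Let $w\in F_j$ be a reduced word of length at most $N$ whose rightmost letter is $g_j^{\pm1}$. If $\xi$ and $\xi'$ are $C$-flat, then $|\langle\pi(w)\xi,\xi'\rangle|\leq20C|w|/\sqrt{N}$.
\end{lemma}
\begin{proof}
Let $\varphi$ and $\varphi'$ be the functions from the definition. Denote by $(wx,k')$ the image of $(x,k)$ under $w$, and by $\kappa,\kappa'$ the tails of $k,k'$. We have to estimate
\begin{equation}\label{eqn:sum}
\sum_{x\in X}\ \sum_{k\text{ primitive}}\|\xi(x,k)\|\,\|\xi'(wx,k')\|.
\end{equation}
Call a set of pairs $(x,k)$ \textit{$\delta$-small} if it involves at most $\delta|X|$ points $x$ for each value of $\kappa$, or at most $\delta|X|$ points $x$ for each value of $\kappa'$. By flatness and the Cauchy--Schwarz inequality, such a set contributes at most $C\sqrt{\delta}$.

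Let $f_1,\ldots,f_s$ be as in (E). The pairs for which two of these edges have the same band form a $2|w|^2/N$-small set, which we discard. Let $B$ be the target of $f_1$ and $B'$ the rest of its band. Now only the first step of $w$ changes the rows in $B\cup B'$. A bar will denote reduction modulo $p$.

\textit{Case 1: $\bar k_{B'}=0$.} The second operation in $\Lambda_{f_1}$ and its inverse are then trivial on $\bar k$, and $\bar k'_{B'}=0$. If $\bar k_B\neq0$, then $B$ is the only block of its band on which $\bar\kappa$ is nonzero. By (E), these pairs form a $2/N$-small set. The same applies to the pairs with $\bar k'_B\neq0$, with $\kappa'$ in place of $\kappa$.

Suppose that $\bar k_B=\bar k'_B=0$. Then the vector added in the first operation vanishes modulo $p$. This means that $\bar k_{I_{<j}}=0$ and $Q\bar k^*=0$, where $Q$ and $k^*$ refer to $f_1$. Since $k$ is primitive, $\bar\kappa\neq0$. The first nonzero row of $\bar\kappa$ is not in $B$, and it is hidden from at most a fraction $1/N$ of the edges of type $j$. If it is not hidden, then $\bar k^*\neq0$, and a random $Q$ annihilates $\bar k^*$ with probability at most $2^{-N}$. By (E), these pairs form a $4/N$-small set.

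\textit{Case 2: $\bar k_{B'}\neq0$.} Let $W$ be the union of the targets of $f_1,\ldots,f_s$, so $|W|\leq Nb_j$. Let $v$ and $v'$ be the restrictions of $k$ and $k'$ to $I_{\geq j}\setminus W$. The first operations, and the letters of types less than $j$, do not affect these rows. Since the bands are distinct, the second operations involve only these rows. Therefore
\[
v'=\gamma_s^{\pm1}\cdots\gamma_1^{\pm1}v,
\]
where $\gamma_i$ comes from the label of $f_i$ and acts on the rows prescribed by that label. Let $\Phi'(v)^2$ be the sum of $\varphi'(\kappa)^2$ over all tails extending $v$. Define $\Phi(v)$ in the same way from $\varphi$ if $\bar v_{B'}\neq0$, and put $\Phi(v)=0$ otherwise. Both functions have $\ell^2$-norm at most one. By the Cauchy--Schwarz inequality, flatness and (E), Case~2 contributes at most
\begin{equation}\label{eqn:case2}
2C\;\mathbb{E}\sum_v\Phi(v)\,\Phi'(\gamma_s^{\pm1}\cdots\gamma_1^{\pm1}v).
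\end{equation}
Here the labels are independent, and the sum is taken to be zero if two bands coincide.

Fix all entries of the labels except $\gamma_1$, and let $\Gamma_j$ act on the rows in $B'\cup S_j$. An orbit on which $\bar v_{B'}\neq0$ is a disjoint union of cosets $v+U_a$, where $a$ is the first primitive row of $v_{B'}$. The tails extending the points of such a coset form $|R|^{2|W|}$ cosets of $U_a$. By Lemma~\ref{lem:good}, the support of $\Phi$ occupies at most a fraction $1/|R|$ of every orbit. So the projection of $\Phi$ onto the $\Gamma_j$-invariant functions has norm at most $|R|^{-1/2}\leq N^{-1/2}$. By the choice of $\mu_j$, the expression (\ref{eqn:case2}) is at most $2C(N^{-1/2}+N^{-1})$.

Adding the five contributions to (\ref{eqn:sum}) gives the required bound.
\end{proof}

\textbf{Passing to the limit.}
We now combine the two lemmas with Proposition~\ref{prop:criterion}.

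\begin{proposition}\label{prop:primitive}
There exists $N$ such that $\|\pi(A)\|\leq\rho+4\eps$ for all but finitely many primes $p$ and all $n\geq1$.
\end{proposition}
\begin{proof}
Otherwise, for every $N$ we can choose $p$ and $n$ such that Lemma~\ref{lem:escape} holds for all $j$, while the corresponding representation $\pi_N$ on $\cH_N$ has $\|\pi_N(A)\|>\rho+4\eps$. Let $\pi_\infty$ be the ultraproduct of these representations along a nonprincipal ultrafilter. All limits in $N$ below are taken along this ultrafilter. We have $\|\pi_\infty(A)\|\geq\rho+4\eps$. We obtain a contradiction by verifying the conditions of Proposition~\ref{prop:criterion}.

Fix $j$. Let $\cH^{\mathrm{good}}$ be the subspace represented by sequences $(\xi_N)$ supported on good tails. Call a bounded sequence supported on bad tails \textit{thin} if
\[
\lim_N\ \max_\kappa\frac{|\{x\in X : \xi_N[x,\kappa]\neq0\}|}{|X|}=0.
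\]
Let $\cH^{\mathrm{thin}}$ be the closure of the subspace represented by thin sequences. These two subspaces are orthogonal and $F_{j-1}$-invariant. Let $\cK_j$ be the orthogonal complement of their sum.

\textit{Condition (a).} It suffices to estimate $\langle A\Xi,\Xi\rangle$ for finite sums $\Xi=\sum_gg\otimes\xi_g$ in the induced representation, where $g$ runs over coset representatives of $F_{j-1}$. This quantity is the limit of the same quantities for representing vectors $\Xi_N$. By the definition of a good tail, we get $\nu_{j-1}(\cH^{\mathrm{good}})\leq\rho+2\eps$.

Now let the $\xi_g$ be represented by thin sequences. At stage $N$, the space on which $A$ acts is an orthogonal sum over the tails $\kappa$ and the vertices $(y,x)$ of $Y$, where the translate by $g$ of a vector supported at $x$ is assigned to $gx$. The operator $A$ preserves $\kappa$ and acts by unitary maps along the edges of $Y$. Let $\varphi_\kappa(y,x)$ be the norm of the corresponding component of $\Xi_N$. The support of $\varphi_\kappa$ has density at most $\delta_N$ in $V(Y)$, where $\delta_N$ does not depend on $\kappa$ and tends to zero. Hence
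\[
|\langle A\Xi_N,\Xi_N\rangle|\leq\sum_\kappa\langle A_Y\varphi_\kappa,\varphi_\kappa\rangle\leq(\lambda(Y)+d\delta_N)\|\Xi_N\|^2,
\]
where $A_Y$ is the adjacency matrix of $Y$. Thus $\nu_{j-1}(\cH^{\mathrm{thin}})\leq\rho+\eps$.

\textit{Condition (b).} A unit vector $\xi\in\cK_j$ can be represented by vectors $\xi_N$ of norm at most one that are supported on bad tails. Put $\varphi(\kappa)^2=\sum_x\xi_N[x,\kappa]^2$. Let $\xi_N^{C}$ be the restriction of $\xi_N$ to the pairs $(x,\kappa)$ with $\xi_N[x,\kappa]^2>C\varphi(\kappa)^2/|X|$. Then $\xi_N-\xi_N^C$ is $C$-flat, and $\xi_N^C$ involves at most $|X|/C$ points $x$ for each $\kappa$. We have
\[
\lim_{C\to\infty}\lim_N\|\xi_N^C\|=0.
\]
Indeed, suppose that this limit equals $2\alpha>0$. Let $C_N$ be the largest integer $C\leq N$ with $\|\xi_N^C\|\geq\alpha$. Then $\lim_NC_N=\infty$, and $(\xi_N^{C_N})$ is a thin sequence that is not orthogonal to $\xi$. This is impossible.

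Let $w\in F_j\setminus F_{j-1}$. Since $\cK_j$ is $F_{j-1}$-invariant, we may assume that the rightmost letter of $w$ is $g_j^{\pm1}$. By Lemma~\ref{lem:escape}, we have $\langle\pi_\infty(w)\xi,\xi'\rangle=0$ whenever $\xi$ and $\xi'$ are represented by $C$-flat vectors with a fixed $C$. Such vectors approximate every unit vector of $\cK_j$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Take $N$ from Proposition~\ref{prop:primitive}, and let $p$ be a prime for which its conclusion holds. The functions on $Y_{p,n}$ with non-primitive frequencies are exactly those pulled back from $Y_{p,n-1}$. The functions with primitive frequencies pull back to $\mathbb{C}^{V(G)}\otimes\cH$, because $\chi_k(hu)=\chi_{kh}(u)$. Therefore $\lambda(Y_{p,n})\leq\max(\lambda(Y_{p,n-1}),\rho+4\eps)$. Since $Y_{p,0}=Y$ and $\lambda(Y)\leq\rho+\eps$, the theorem follows by induction.
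\end{proof}

\section{Mealy automata and lifting rules}\label{sect:automata}

In this section, we express the graphs $Y_{p,n}$ in terms of automata. Affine maps were realized by finite automata in \cite{BS}. To obtain a reversible automaton we use expansions in a rational function, in the spirit of \cite{SS}.

A Mealy automaton $M$ consists of a finite set of states, a finite alphabet $\Sigma$, and one transition $b\xrightarrow{x|y}a$ for every state $b$ and letter $x$. It is \textit{reversible} if, for each $x$, the map $b\mapsto a$ is a bijection. The following definition is from \cite[Section~5]{BGV}.

\begin{definition}
Let $M$ be reversible, and let $Y$ be a graph whose edges are oriented and labeled by states. The \textit{lift} $L_M(Y)$ has the vertex set $\Sigma\times V(Y)$. For every edge $v\xrightarrow{a}u$ of $Y$ and every $x\in\Sigma$, it has the edge $xv\xrightarrow{b}yu$, where $b\xrightarrow{x|y}a$ is the unique transition that reads $x$ and ends at $a$.
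\end{definition}

Apply Theorem~\ref{thm:affine} with $\cO=\bF_2[t]$, and write $\phi_f(v)=\Theta_fv+c_f$ for $v\in\cO^D$. Fix a prime $p$ for which the theorem holds and whose degree exceeds the degrees of all coefficients of the maps $\phi_f^{\pm1}$. Let $\Sigma\subset\cO^D$ be the set of vectors with entries of degree less than $\deg p$. For an edge $f$ and $x\in\Sigma$, division with remainder gives
\[
\Theta_fx=x'+px'',\qquad x',x''\in\Sigma.
\]

\begin{proof}[Proof of Theorem~\ref{thm:rule}]
Let $M$ have the set of states $E(Y)\times\Sigma$ and the transitions
\[
(f,c+x'')\xrightarrow{\ x\,|\,x'+c\ }(f,c),\qquad f\in E(Y),\quad c,x\in\Sigma.
\]
For each $x$, it acts on the states by translations, so it is reversible. Label each edge $f$ of $Y$ by $(f,c_f)$. The rule $L_M$ lifts an edge $v\to u$ with label $(f,c)$ to the edges $xv\to yu$ with labels $(f,\tilde c)$, where $y=x'+c$ and $\tilde c=c+x''$. With $\varpi=p/(p+1)$, we have
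\begin{equation}\label{eqn:carry}
\Theta_f\frac{x}{p+1}+c=\frac{y}{p+1}+\varpi\tilde c.
\end{equation}
Since $\varpi$ is a uniformizer at $p$, the formula
\[
[x_n\ldots x_1]=\frac{1}{p+1}\sum_{i=1}^nx_i\varpi^{i-1}
\]
defines a bijection $\Sigma^n\to(\cO/p^n)^D$. Consider an edge of $L_M^n(Y)$ over $f$ that goes from $x_n\ldots x_1v$ to $y_n\ldots y_1u$. Multiply the identity (\ref{eqn:carry}) for the $i$-th lift by $\varpi^{i-1}$ and sum over $i$. We get
\[
\Theta_f[x_n\ldots x_1]+c_f\equiv[y_n\ldots y_1]\pmod{p^n}.
\]
Hence $L_M^n(Y)\cong Y_{p,n}$, and the theorem follows from Theorem~\ref{thm:affine}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Encode a vertex of $Y_{p,n}$ by a vertex of $Y$, followed by the ordinary digits $x_1,\ldots,x_n\in\Sigma$ of $v=\sum_i x_ip^{i-1}$. This takes $a+bn$ bits, where $a=\log_2|V(Y)|$ and $b=D\deg p$. The first digit of $\phi_f(v)$ is $x_1'+c_f$, and for $i\geq2$ its $i$-th digit is $x_i'+x_{i-1}''$. The maps $\phi_f^{-1}$ are given by formulas of the same kind. So each digit of a neighbor is a fixed function of the vertex of $Y$ and of at most two consecutive digits.
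\end{proof}

\end{document}
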